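\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Id}{{\rm Id}}

\title{Online dimension reduction,\\ and the tradeoff between distortion and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dimension reduction theorem for deterministic online embeddings against an adaptive adversary. Any $n$ Euclidean points can be embedded online in dimension $n^\alpha$ with polylogarithmic distortion, for every fixed $\alpha>0$, and also with both dimension and distortion $n^{o(1)}$. For general metrics we determine the tradeoff between the two parameters up to a subpolynomial factor: the least dimension of a normed space that allows distortion $D\in[3,\sqrt n]$ is $n^{1+o(1)}/D^2$. In $\ell_\infty$ there is a threshold at distortion $2$: dimension $O(n\log n)$ suffices above it, and exponential dimension is needed below it.
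\end{abstract}

\section{Introduction}
Three classical theorems describe how an $n$-point metric fits into a normed space. Fr\'echet's embedding places it isometrically in $\ell_\infty^n$. Bourgain's theorem~\cite{Bou} places it in $\ell_2$ with distortion $O(\log n)$. The Johnson--Lindenstrauss lemma~\cite{JL} then reduces the dimension of any Euclidean image to $O(\log n)$. This paper gives online counterparts of the first and the third.

In an {\em online} embedding the points $x_1,\ldots,x_n$ of a metric space $(X,d)$ are exposed in turn, each with its distances to its predecessors. The image $\phi(x_t)$ must be fixed before $x_{t+1}$ is seen. The {\em expansion} and the {\em contraction} of $\phi$ are
\[
\max_{x\ne y}\frac{\|\phi(x)-\phi(y)\|}{d(x,y)}\qquad\mbox{and}\qquad \max_{x\ne y}\frac{d(x,y)}{\|\phi(x)-\phi(y)\|}\,,
\]
and its {\em distortion} is their product. All our algorithms are deterministic, so the adversary may choose each point after seeing the earlier images. The number $n$ is known in advance, nothing is assumed about the aspect ratio, and running time is not considered.

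Adaptivity is what makes dimension reduction hard here. After $k+1$ linearly independent points, the adversary knows a vector in the kernel of any linear map into $\R^k$. Nor can a nonlinear map be fixed in advance, since there is no bi-Lipschitz map of $\R^{k+1}$ into $\R^k$. The embedding has to be built in response to the input.

\subsection{Previous Work}
Probabilistic online embeddings against a non-adaptive adversary were introduced in~\cite{IMSZ} and developed in~\cite{BFU}. The deterministic setting was studied by Newman and Rabinovich~\cite{NR}. They proved that distortion $\Omega(\sqrt{n/k})$ is unavoidable in any $k$-dimensional normed space. They also gave embeddings at the two extremes: distortion $O(n4^n)$ in dimension one, and distortion $1+\epsilon$ in $\ell_\infty$ of dimension $(n/\epsilon)^{O(n)}$. They asked what happens at the intermediate dimensions.

Bhore, Filtser and T\'oth~\cite{BFT} obtained distortion $O(\sqrt n\log n)$ in $\ell_2$, which is optimal up to the logarithm. Their host has unrestricted dimension, which may be taken to be $n$. Licht, Newman and Rabinovich~\cite{LNR} treat constant dimension for special inputs, such as fixed solid graphs and ultrametrics. We know of no published bound for general metrics that gives distortion $o(\sqrt n)$ in polynomial dimension, or distortion $n^{1/2+o(1)}$ in dimension $n^{1-\Omega(1)}$.

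For Euclidean inputs, linear sketches are known to fail against adaptive queries~\cite{HW}. Positive results restrict the adversary computationally~\cite{BRVV}, or preserve the distances from new points to a fixed set but not those among the new points~\cite{NN}.

Our construction borrows several ideas. We repeatedly add a small correction that is orthogonal to the derivative of the current map and accounts for the missing part of the metric. This is Nash's scheme~\cite{Nash}; Tao~\cite{Tao} used such orthogonality to bound the dimension of a bi-Lipschitz embedding. Colored nets go back to Assouad~\cite{As}. We extend maps by Whitney-type partitions of unity as in~\cite{LN,LS}, and the clustering in Lemma~\ref{lem:cover} resembles the network decomposition of~\cite{AGLP}.

\subsection{Our Results}
\begin{enumerate}
\item {\bf Dimension reduction in $\ell_2$.} For every integer $1\le h\le(\log n)^{1/4}$, Euclidean metrics embed online into $\ell_2$ of dimension $n^{O(1/h)}$ with distortion $(2^{h^2}\log n)^{O(h)}$ (Theorem~\ref{th:JL}). This is the main result. A constant $h$ gives polylogarithmic distortion in dimension $n^\alpha$. The largest $h$ makes both parameters $2^{O(\log^{3/4}n)}$.

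\item {\bf Into $\ell_\infty$ with constant distortion.} Every metric embeds online with distortion $2+\epsilon$ in dimension $O(\epsilon^{-1}n\log(n/\epsilon))$ (Theorem~\ref{th:two}). For fixed $\epsilon$ this dimension is optimal up to the logarithm. Any distortion below $2$ requires dimension $\Omega(2^n/n)$ (Theorem~\ref{th:below}).

\item {\bf Distortion and dimension.} For $2\le p\le\infty$ and $2^{O(\log^{3/4}n)}\le k\le n$, the optimal distortion of an online embedding of general metrics into $\ell_p^k$ is
\[
n^{1/2+o(1)}\cdot k^{1/p-1/2}
\]
(Theorem~\ref{th:trade}). Thus the lower bound $\Omega(\sqrt{n/k})$ of~\cite{NR} is tight up to $n^{o(1)}$ throughout this range, and $\ell_\infty^k$ attains it. In $\ell_2$, distortion $n^{1/2+o(1)}$ is already possible in dimension $n^{o(1)}$.
\end{enumerate}
{\bf Open questions:} Theorem~\ref{th:JL} does not reach the offline parameters. We do not know whether constant distortion is possible in dimension $n^\alpha$, let alone $O(\log n)$. Theorem~\ref{th:trade} leaves a factor $2^{O(\log^{3/4}n)}$, and does not cover smaller dimensions. The dimension of $\ell_\infty$ needed for distortion exactly $2$ is also left open.

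\section{A lower bound for embeddings into normed spaces}
The following bound is due to Newman and Rabinovich~\cite{NR}. We recall the argument in a form that does not assume the embedding to be non-contracting.

\begin{theorem}[\cite{NR}]\label{th:NR}
Every online embedding of $n$-point metrics into $\ell_2$ has worst-case distortion at least $\sqrt{\lfloor n/2\rfloor}$. Hence the distortion is at least $\sqrt{\lfloor n/2\rfloor/k}$ in any $k$-dimensional normed space, and at least $\sqrt{\lfloor n/2\rfloor}\,k^{1/p-1/2}$ in $\ell_p^k$ for $p\ge2$.
\end{theorem}
\begin{proof}
The adversary starts with a single edge. At each step it replaces the current edge $uv$ by a $4$-cycle $uxvy$ with edges of half the length, and continues with the most stretched of the four. Let $s_i$ be the stretch of the current edge after $i$ steps, and let $\mu$ be the least stretch of any pair at the end. In $\ell_2$ the squared sides of a quadrilateral sum to at least its squared diagonals, so $s_{i+1}^2\ge s_i^2+\mu^2$. As $s_0\ge\mu$, the final expansion is at least $\mu\sqrt{\lfloor n/2\rfloor}$.

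The other claims follow by composing with a linear map into $\ell_2^k$. Its distortion is at most $\sqrt k$ by John's theorem, and is $k^{1/2-1/p}$ for the identity on $\ell_p^k$.
\end{proof}

\section{Online embedding into $\ell_\infty$ with $(2+\epsilon)$ distortion}
\begin{theorem}\label{th:two}
For $\epsilon\in(0,1]$, every $n$-point metric can be embedded online into $\ell_\infty^k$, where $k=O(\epsilon^{-1}n\log(n/\epsilon))$, with no expansion and with contraction at most $2+\epsilon$.
\end{theorem}
\begin{theorem}\label{th:below}
For $n\ge4$, an online embedding of $n$-point metrics into $\ell_\infty^k$ whose distortion is always less than $2$ must have $k\ge(2^{n-3}-1)/(n-3)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{th:two}}
Let $\gamma=\epsilon/20$. Let $\rho_t(z)$ be the distance from $z$ to $\{x_1,\ldots,x_t\}$, and put $\delta_t=\rho_{t-1}(x_t)$. The first coordinate is $d(\cdot,x_1)$. For every $t\ge2$ and every integer $i$ with $1/2\le(1+\gamma)^i\le n/\gamma$ there is a coordinate
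\[
f_{t,i}(z)={\rm median}\,\{\,-\rho_{t-1}(z),\ \ (1+\gamma)^i\delta_t-d(z,x_t),\ \ \rho_{t-1}(z)\,\}.
\]
It is $1$-Lipschitz. It vanishes on the points exposed before $x_t$, so it can be computed online.

Consider a pair $x,y$, and scale so that $d(x,y)=1$. It suffices to separate it by $1/2-2\gamma\ge1/(2+\epsilon)$. Let $m_t=\min\{\rho_t(x),\rho_t(y)\}$. If $m_1\le1/4$, the first coordinate separates the pair by $1/2$. Otherwise, since $m_n=0$, some interval $[m_t,m_{t-1}]$ overlaps $[1/4-\gamma,1/4]$ in length at least $\gamma/n$. For this $t$,
\[
m_t<1/4,\qquad m_{t-1}>1/4-\gamma,\qquad \delta_t\ge m_{t-1}-m_t\ge\gamma/n .
\]
Since $m_t<m_{t-1}$, we may assume $d(x,x_t)=m_t<1/4$, and then $d(y,x_t)>3/4$.

If $\delta_t\le1$, one of the allowed $i$ has $1/2\le(1+\gamma)^i\delta_t\le(1+\gamma)/2$. Then $f_{t,i}(x)\ge1/4-\gamma$ and $f_{t,i}(y)\le-1/4+\gamma$.

If $\delta_t>1$, take $i=0$. The triangle inequality gives $\rho_{t-1}(x)\ge\delta_t-d(x,x_t)$, so $f_{t,0}(x)\ge\delta_t-1/4$. On the other hand, $f_{t,0}(y)\le\max\{0,\delta_t-d(y,x_t)\}\le\delta_t-3/4$. \qed

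\subsection{The Lower Bound}
We prove Theorem~\ref{th:below}. The adversary exposes $n-2$ points at pairwise distance $2$. They have $2^{n-3}-1$ partitions $\{A,B\}$ into nonempty parts. A coordinate {\em splits} a partition if all its values on one part exceed all its values on the other. Each coordinate splits at most $n-3$ partitions. So if $k$ is too small, some $\{A,B\}$ is split by no coordinate.

The adversary now exposes $x$, at distance $1$ from the points of $A$ and $3$ from those of $B$. It then exposes $y$, with the roles of $A$ and $B$ reversed and with $d(x,y)=4$. This is a metric. Let $L$ be the final expansion. For every coordinate $f$ there are $a\in A$ and $b\in B$ with $f(a)\le f(b)$, whence $f(x)-f(y)\le2L$. Symmetrically, $f(y)-f(x)\le2L$. The contraction is therefore at least $2/L$. \qed

\section{Online embedding of Euclidean metrics in low dimension}
\begin{theorem}\label{th:JL}
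Let $1\le h\le(\log n)^{1/4}$ be an integer. Every $n$-point Euclidean metric can be deterministically embedded online into $\ell_2^k$, where $k=n^{O(1/h)}$, with no expansion and with contraction $(2^{h^2}\log n)^{O(h)}$. The implied constants are absolute.
\end{theorem}

We cut the input into $b\approx n^{1/h}$ consecutive blocks and embed each recursively. The blocks cannot get disjoint coordinates, as this would multiply the dimension by $b$. Their expansions cannot be allowed to add up either.

For the first problem, we extend the embedding of each block to the later points by a smooth map whose derivative has low rank. Near a new point, the earlier blocks then occupy few directions of the host, and the new block uses the remaining ones. For the second problem, if $D$ is the derivative of the earlier blocks, the new block embeds only the residual quadratic form $|v|^2-|Dv|^2$.

\paragraph{Conventions.}
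Coordinates can be assigned online by Gram--Schmidt, so we regard the input $X$ as a sequence of at most $n$ points of $\R^n$. A repeated point keeps its image, so we assume the points distinct. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the norm of a linear or bilinear map. Logarithms are binary. Set
\[
b=\lceil n^{1/h}\rceil,\quad q=\lceil n^{1/h^2}\rceil,\quad \chi=h^2q,\quad R=20^{h^2},\quad \beta=\lceil\log n\rceil,\quad \eta=n^{-5}.
\]
For bounded $h$ the identity map proves the theorem. We may therefore assume that $h$, and hence $n$, exceeds a large constant. Then $b,\chi,R,\beta$ are at most $n^{1/10}$. So are all the host dimensions and contraction bounds in our induction, as computed in Section~\ref{sec:concl}.

Our maps will also be defined near some input points. We call $G$ {\em $r$-smooth at} an input point $x$ if:
\begin{itemize}
\item $G$ is defined and $C^2$ on the ball $B(x,r)$, consistently with its values at all input points in this ball;
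\item $\|DG\|\le1$ and $\|D^2G\|\le1/r$ on this ball;
\item the restriction of $G$ to this ball is determined when $x$ is exposed.
\end{itemize}

\subsection{Online partitions of unity}
\begin{lemma}\label{lem:cover}
Let at most $n$ points $y_1,y_2,\ldots$ of a known metric space $(Y,\delta)$ be exposed. One can declare some of them, upon exposure, to be {\em centers}, and give each center $a$ one of $\chi$ colors and a $1$-Lipschitz function $u_a:Y\to[0,1]$, so that:
\begin{enumerate}
\item[(a)] $u_a$ vanishes outside $B(a,R)$.
\item[(b)] On each ball $B(y_t,1)$, at most one function of each color is not identically $0$, and some function is identically $1$.
\item[(c)] On $B(y_t,1)$ all the functions are determined at time $t$, and those of later centers vanish.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta_\ell=10\cdot20^\ell$. We maintain nets $N_0,N_1,\ldots$, and offer each new point to $N_0$. Suppose a point is offered to $N_\ell$. If it is within $\theta_\ell$ of a current member, it is {\em attached} to one such member. Otherwise it joins $N_\ell$, and we count the earlier members within distance $10\theta_\ell$ of it. If there are fewer than $q$, it becomes a center, with a color $(\ell,i)$, $1\le i\le q$, that none of them has. Otherwise it is offered to $N_{\ell+1}$.

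The balls of radius $10\theta_\ell$ around the points of $N_{\ell+1}$ are disjoint, and each contains more than $q$ points of $N_\ell$. So $|N_{\ell+1}|\le|N_\ell|/(q+1)$, the net $N_{h^2}$ is empty, and $\chi$ colors suffice. Following attachments leads from $y_t$ to a center $a(t)$ exposed no later than $y_t$. If its color is $(\ell,i)$, then $\delta(y_t,a(t))\le\theta_0+\dots+\theta_\ell\le1.1\theta_\ell$. With $\delta(z,\emptyset)=\infty$, put
\[
v_t(z)=\min\big\{1,\ (5-\delta(z,y_t))_+,\ (\delta(z,\{y_1,\ldots,y_{t-1}\})-1)_+\big\},\qquad u_a=\max_{t:\,a(t)=a}v_t .
\]
The function $u_a$ is supported within $1.6\theta_\ell<R$ of $a$. Centers of the same color are more than $10\theta_\ell$ apart. This gives (a) and the first part of (b). If $t'$ is the first index with $\delta(y_t,y_{t'})\le3$, then $v_{t'}=1$ on $B(y_t,1)$, which completes (b). Finally, $v_{t'}$ vanishes on $B(y_t,1)$ whenever $t'>t$, which gives (c).
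\end{proof}

We need a smooth version in which the scale depends on the location. A {\em gauge} is a $\frac1{100R}$-Lipschitz function $\sigma:\R^n\to[0,\infty)$ with finitely many zeros. It must be known before any point of $X_\sigma=\{x\in X:\sigma(x)>0\}$ is exposed. For $x\in X_\sigma$ let
\[
B_x=B(x,\sigma(x)/4),\qquad C_x=B(x,3R\sigma(x)).
\]
We call $C_x$ the {\em cell} of $x$. On it, $\sigma$ is within $3\%$ of $\sigma(x)$.

\begin{lemma}\label{lem:pu}
Given a gauge, one can choose online centers $a\in X_\sigma$, colored with $\chi$ colors, and nonnegative $C^2$ functions $\varphi_a$ on $\bigcup_{x\in X_\sigma}B_x$ with the following properties. Say that $a$ {\em serves} $x$ if $\varphi_a$ is not identically $0$ on $B_x$. For every $x\in X_\sigma$:
\begin{enumerate}
\item[(a)] All the $\varphi_a$ are determined on $B_x$ when $x$ is exposed, and no later center serves $x$.
\item[(b)] At most one center of each color serves $x$. If $a$ serves $x$, then $B_x\subseteq C_a$.
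\item[(c)] On $B_x$, the vector $\varphi=(\varphi_a)_a$ satisfies $|\varphi|=1$, $\|D\varphi\|=O(\beta/\sigma(x))$ and $\|D^2\varphi\|\le n^2/\sigma(x)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cover} to $X_\sigma$ in the path metric $\delta$ on $\{\sigma>0\}$ with length element $|dz|/\sigma(z)$. In this metric $\ln\sigma$ is $\frac1{100R}$-Lipschitz. Hence the $\delta$-ball of radius $R$ around $a$ lies in the Euclidean ball $B(a,1.1R\sigma(a))$. Also, the Euclidean ball $B(x,\sigma(x)/2)$ lies in the unit $\delta$-ball around $x$. Extended by zero, $u_a$ is $(1.1/\sigma(a))$-Lipschitz on $\R^n$.

Let $\hat u_a$ be the convolution of $u_a$ with the probability density proportional to $(1-|z|/r)_+$, where $r=\sigma(a)/10$. The gradient of this density has $L_1$ norm $(n+1)/r$. So $\hat u_a$ is $C^2$, with $|\nabla\hat u_a|\le1.1/\sigma(a)$ and $\|D^2\hat u_a\|=O(n/\sigma(a)^2)$.

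The function $\hat u_a$ vanishes outside $B(a,1.2R\sigma(a))$. If this ball meets $B_x$, then $\sigma(x)$ is within $2\%$ of $\sigma(a)$ and $B_x\subseteq C_a$. In that case $\hat u_a$ on $B_x$ depends only on $u_a$ on $B(x,\sigma(x)/2)$. Thus (b) and (c) of Lemma~\ref{lem:cover} hold for the $\hat u_a$ on $B_x$.

Put $\psi=(\hat u_a^{\,\beta})_a$ and $\varphi=\psi/|\psi|$. Properties (a) and (b) follow. On $B_x$ we have $|\psi|\ge1$, and H\"older's inequality gives
\[
\sum_a\hat u_a^{\,2\beta-2}\le\chi^{1/\beta}|\psi|^{2-2/\beta}\le2|\psi|^2 .
\]
Therefore $\|D\psi\|=O(\beta|\psi|/\sigma(x))$, and $\|D\varphi\|\le\|D\psi\|/|\psi|$ is as claimed. Finally, $\|D^2\varphi\|=O(\|D^2\psi\|+\|D\psi\|^2/|\psi|^2)=O(\sqrt\chi\,\beta n/\sigma(x)^2)$.
\end{proof}

We will use the following dichotomy several times. For input points $x,y$,
\begin{equation}\label{eq:dich}
\mbox{either }\ x\in X_\sigma\mbox{ and }y\in B_x,\qquad\mbox{or }\ \sigma(x),\sigma(y)\le5|x-y| .
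\end{equation}

\subsection{Extending an embedding to the later points}
The first lemma separates pairs at the scale of a given gauge.

\begin{lemma}\label{lem:sep}
For every gauge $\sigma$ there is an online non-expanding map $W_\sigma:X\to\R^{O(\chi\beta)}$ such that:
\begin{enumerate}
\item[(a)] $|W_\sigma(x)-W_\sigma(y)|=\Omega(\sigma(x)/\beta)$ whenever $|x-y|\ge7R\sigma(x)$.
\item[(b)] At every $x\in X_\sigma$, the map is $(\sigma(x)/n^3)$-smooth and its derivative has rank at most $\chi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $n$ unit vectors in $\R^{O(\beta)}$ with pairwise inner products at most $1/2$. The host consists of $\chi$ orthogonal copies of this space, one for each color. A center $a=x_t$ gets the $t$-th vector, placed in the copy of its color; call it $w_a$. Let
\[
W(z)=\sum_a\sigma(a)\varphi_a(z)w_a ,
\]
and let $W=0$ where $\sigma=0$. On $B_x$, the map $W$ takes values in the span of at most $\chi$ orthonormal vectors. There $\sigma(x)/2\le|W|\le2\sigma(x)$, $\|DW\|=O(\beta)$ and $\|D^2W\|\le2n^2/\sigma(x)$. By (\ref{eq:dich}), its expansion is $O(\beta)$.

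If $|x-y|\ge7R\sigma(x)>0$, no cell contains both points, so no center serves both. By Cauchy--Schwarz, $\langle W(x),W(y)\rangle\le\frac12|W(x)||W(y)|$. Hence $|W(x)-W(y)|^2\ge\frac34|W(x)|^2$. Let $W_\sigma$ be $W$ divided by a suitable constant times $\beta$.
\end{proof}

Call $(m,k,K)$ {\em achievable} if sequences of at most $\min\{m,n\}$ points of $\R^n$ can be embedded online into $\R^k$ with no expansion and with contraction at most $K$.

\begin{lemma}\label{lem:ext}
Let $(m,k,K)$ be achievable. Let $Z$ consist of the first $m$ points of $X$ (all of $X$ if it is shorter), and let $\rho=\dist(\cdot,Z)$. There is an online non-expanding map $G:X\to\R^{k+O(\chi\beta^2)}$ such that:
\begin{enumerate}
\item[(a)] Pairs with $|x-y|\ge\eta^5\max\{\rho(x),\rho(y)\}$ are contracted by at most $K_1=O(KR\beta^{3/2})$.
\item[(b)] At every $x\in X\setminus Z$, the map is $\eta^6\rho(x)$-smooth and its derivative has rank $O(\chi\beta)$.
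\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the given embedding of $Z$, and let $\bar z$ denote a point of $Z$ nearest to $z$. Consider the gauges $\sigma_i=2^{-i}\rho/(100R)$ for $0\le i\le I=\lceil5\log(1/\eta)\rceil$. Using Lemma~\ref{lem:pu} for $\sigma_0$, put $E=F$ on $Z$, and
\[
E(z)=\sum_a\varphi_a(z)^2F(\bar a)\qquad\mbox{on the balls }B_x .
\]
If $a$ serves $x$, then $|a-x|\le0.03\rho(a)$, and so $|\bar a-\bar x|\le3\rho(x)$. On $B_x$, write $E-F(\bar x)=\sum_a\varphi_a^2\,(F(\bar a)-F(\bar x))$. This shows that there
\[
|E-F(\bar x)|\le3\rho(x),\qquad\|DE\|=O(R\beta),\qquad\|D^2E\|=O(R^2n^2/\rho(x)),
\]
and that $DE$ has rank at most $\chi$. For all input points, with $d=|x-y|$, we get
\[
|E(x)-E(y)|\le d+4\rho(x)+4\rho(y).
\]
So by (\ref{eq:dich}) the expansion of $E$ is $O(R\beta)$. Divide $E$ by a suitable constant times $R\beta$, concatenate it with $W_{\sigma_0},\ldots,W_{\sigma_I}$, and divide the result by $\sqrt{I+2}$. This is $G$. It is non-expanding, and (b) holds since $\sigma_I/n^3\ge\eta^6\rho$.

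For (a), assume $\rho(x)\ge\rho(y)$. If $\rho(x)\le d/(20K)$, then
\[
|E(x)-E(y)|\ge|\bar x-\bar y|/K-6\rho(x)\ge0.6\,d/K .
\]
Otherwise take the least $i$ with $7R\sigma_i(x)\le d$. It exists because $d\ge\eta^5\rho(x)$. If $i>0$ then $\sigma_i(x)\ge d/(14R)$, and if $i=0$ then $\sigma_i(x)\ge d/(2000KR)$. In both cases $W_{\sigma_i}$ separates the pair by $\Omega(d/(KR\beta))$.
\end{proof}

\subsection{Gluing maps that live on different scales}
\begin{definition}\label{def:sys}
A {\em layered system} is an ordered family of {\em layers}. Each layer consists of:
\begin{itemize}
\item a gauge $\sigma$, with the centers and functions of Lemma~\ref{lem:pu};
\item a set of {\em active} centers, where activity is decided upon exposure;
\item for every symmetric matrix $A$ with $\sqrt\eta\,\Id\preceq A\preceq2\,\Id$, an online non-expanding map $G_A$ of the sequence $A(X_\sigma)$ into $\R^k$, called a {\em patch}.
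\end{itemize}
A center $a$ is always considered together with its layer, and we write $s_a=\sigma(a)$. The following conditions are required, with parameters $\omega$ and $\nu$.
\begin{enumerate}
\item[(L1)] At most $n^2$ layers have active centers.
\item[(L2)] Suppose $a$ is active, $a'$ is active in an earlier layer, and $C_a$ meets $C_{a'}$. Then $s_a\le\eta^5s_{a'}$. Moreover, every patch $G_A$ of the layer of $a'$ is $\eta^{-2}s_a$-smooth at $Aa$, and its derivative there has rank at most $\omega$.
\item[(L3)] For each $a$, the centers $a'$ in {\rm(L2)} belong to at most $\nu$ layers.
\end{enumerate}
Let $x,y\in X$ and $d=|x-y|>0$. A layer {\em handles} the pair with contraction $K'\ge1$ if $d\le\eta^2\sigma(x)/4$, all its centers with $\varphi_a(x)\ne0$ are active, and each of its patches satisfies
\[
|A(x-y)|\ge d/2\quad\Longrightarrow\quad|G_A(Ax)-G_A(Ay)|\ge d/K' .
\]
\end{definition}

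The next lemma is the heart of the proof. The expansion does not depend on the number of layers, and $\nu$ enters the dimension only through an additive term.

\begin{lemma}\label{lem:glue}
Given a layered system with $k\le n$, there is an online map $\Phi$ of $X$ into Euclidean space of dimension $2\chi k+\nu\chi^2(\omega+1)$, with expansion at most $2$. A pair handled by some layer with contraction $K'\le\sqrt n$ is contracted by $\Phi$ by at most $3K'$.
\end{lemma}
\begin{proof}
Define $T_\tau:\R^k\to\R^{2k}$ by $T_\tau(u)=\tau\,(\cos(u_i/\tau),\sin(u_i/\tau))_{i\le k}$. It is $1$-Lipschitz, $|T_\tau|=\tau\sqrt k$, and $\|D^2T_\tau\|\le1/\tau$. It contracts distances of at most $\tau$ by a factor of at most $2$.

The host consists of $\chi$ orthogonal copies of $\R^{2k+\nu\chi(\omega+1)}$, one for each color. Discard the layers without active centers, and number the others $\lambda=1,2,\ldots$ in order. This numbering is used only in the analysis. The map $\Phi$ is a sum of one term per layer, and $\Phi_\lambda$ denotes the sum of the first $\lambda$ terms.

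\medskip\noindent{\em \underline{The construction:}}
For an active center $a$ of layer $\lambda$, let
\[
D_a=D\Phi_{\lambda-1}(a),\qquad L_a^2=\max\{1,\|D_a\|^2\}+\eta,\qquad A_a=(L_a^2\,\Id-D_a^TD_a)^{1/2}.
\]
Thus $A_a\succeq\sqrt\eta\,\Id$, and
\begin{equation}\label{eq:slack}
|D_av|^2+|A_av|^2=L_a^2|v|^2\qquad\mbox{for all }v .
\end{equation}
Let $U_a$ be a linear isometry of $\R^{2k}$ into the copy of the color of $a$, with range orthogonal to the range of $D_a$. The term of layer $\lambda$ is
\[
\sum_{a\ {\rm active}}\varphi_a(z)\,U_aP_a(z),\qquad\mbox{where}\quad P_a(z)=T_{\eta^2s_a}\big(G_{A_a}(A_az)\big).
\]
The term is defined by this formula wherever its ingredients are, and is $0$ outside the active cells of the layer. The two definitions agree, since $\varphi_a$ vanishes outside $C_a$. The patch $G_{A_a}$ is started when $a$ is exposed, by replaying the earlier input. This alters no earlier image, because $\varphi_a$ vanishes at the earlier points.

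The following two claims are proved together by induction on $\lambda$. They show in particular that the construction is well defined and online: $D_a$ is known when $a$ is exposed, $U_a$ exists, and $A_a\preceq2\,\Id$.

\begin{claim}\label{cl:flat}
Let $a$ be active in layer $\lambda$. On $C_a$, the map $\Phi_{\lambda-1}$ is $C^2$, is determined when $a$ is exposed, and satisfies $\|D\Phi_{\lambda-1}-D_a\|\le\eta$. The rank of $D_a$ is at most $\nu\chi(\omega+1)$.
\end{claim}
\begin{proof}
Consider an earlier layer, with gauge $\sigma'$. If none of its active cells meets $C_a$, its term vanishes on $C_a$. Otherwise (L2) gives $\sigma'(a)\ge\frac12\eta^{-5}s_a$, so $C_a\subseteq B(a,\sigma'(a)/4)$. On $C_a$ the term then involves only the at most $\chi$ active centers $a'$ that serve $a$ in that layer. None of them is exposed after $a$, and (L2) applies to each. In both cases, the term on $C_a$ can be computed from the centers exposed no later than $a$.

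For such an $a'$ we have $A_{a'}(C_a)\subseteq B(A_{a'}a,\eta^{-2}s_a)$. Hence on $C_a$,
\[
|P_{a'}|\le\eta^2s_{a'}\sqrt k,\qquad\|DP_{a'}\|\le2,\qquad\|D^2P_{a'}\|\le4\Big(\frac{\eta^2}{s_a}+\frac1{\eta^2s_{a'}}\Big).
\]
By Lemma~\ref{lem:pu}(c) and $s_a\le\eta^5s_{a'}$, the second derivative of $\varphi_{a'}U_{a'}P_{a'}$ is $O(\eta^2/s_a)$. Sum over at most $n^2\chi$ centers and multiply by the radius $3Rs_a$. The result is $O(n^2\chi R\eta^2)\le\eta$, as required. Each of at most $\nu\chi$ centers contributes rank at most $\omega+1$ to $D_a$.
\end{proof}

\begin{claim}\label{cl:pyth}
Let $\epsilon=n^{-4}$. For input points $x,y$, put $d=|x-y|$, $\Delta=\Phi_{\lambda-1}(y)-\Phi_{\lambda-1}(x)$ and $\Delta'=\Phi_\lambda(y)-\Phi_\lambda(x)$. Then
\[
|\Delta|^2-\epsilon d^2\ \le\ |\Delta'|^2\ \le\ (1+\lambda\epsilon)\,d^2 .
\]
Also, $\|D\Phi_\lambda\|^2\le1+\lambda\epsilon$ at every active center of a later layer.
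\end{claim}
\begin{proof}
Let $\sigma$ be the gauge of layer $\lambda$. The term of this layer has norm at most $2\eta^2\sqrt k\,\sigma(z)$ at an input point $z$. So in the second case of (\ref{eq:dich}) we have $|\Delta'-\Delta|\le\eta d$, and the inequalities follow by induction.

Suppose then that $y\in B_x$, and let $v=y-x$. Let $a$ range over the active centers serving $x$, and put $p_a=P_a(y)-P_a(x)$. Then
\[
\Delta'=\Delta+\sum_a\varphi_a(x)U_ap_a+e,\qquad e=\sum_a(\varphi_a(y)-\varphi_a(x))\,U_aP_a(y),
\]
and $|e|=O(\beta\eta^2\sqrt k\,d)\le\eta d$. Since $B_x\subseteq C_a$, Claim~\ref{cl:flat} gives $|\Delta-D_av|\le\eta d$. The patches are non-expanding, so $|p_a|\le|A_av|\le2d$. The vectors $U_ap_a$ are pairwise orthogonal, as their colors differ, and $U_ap_a$ is orthogonal to $D_av$. Using $\sum_a\varphi_a(x)\le\sqrt\chi$, we obtain
\begin{equation}\label{eq:pyth}
|\Delta'|^2=|\Delta|^2+\sum_a\varphi_a(x)^2|p_a|^2\pm O(\eta\sqrt\chi)\,d^2 .
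\end{equation}
The error is at most $\epsilon d^2/2$, which gives the lower bound.

For the upper bound, let $S=(1+(\lambda-1)\epsilon)d^2-|\Delta|^2$. By induction, $S\ge0$ and $L_a^2\le1+(\lambda-1)\epsilon+\eta$. By (\ref{eq:slack}),
\[
|p_a|^2\le L_a^2d^2-|D_av|^2\le S+O(\eta)\,d^2 .
\]
Substituting in (\ref{eq:pyth}) and using $\sum_a\varphi_a(x)^2\le1$ gives $|\Delta'|^2\le(1+\lambda\epsilon)d^2$.

Finally, let $x$ be an active center of a later layer. If no active cell of layer $\lambda$ meets the cell of $x$, the derivative at $x$ is unchanged. Otherwise, for an arbitrary vector $v$, repeat the computation with
\[
d=|v|,\quad\Delta=D\Phi_{\lambda-1}(x)v,\quad\Delta'=D\Phi_\lambda(x)v,\quad p_a=DP_a(x)v,\quad e=\sum_a(D\varphi_a(x)v)\,U_aP_a(x).
\]
Here $|p_a|\le|A_av|$ by the smoothness in (L2), and the other estimates are the same.
\end{proof}

\noindent{\em \underline{Bounding the distortion:}}
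By (L1) and Claim~\ref{cl:pyth}, the expansion is at most $2$. Let layer $\lambda$ handle the pair $x,y$. Then $y\in B_x$, so (\ref{eq:pyth}) applies, and now $\sum_a\varphi_a(x)^2=1$.

Suppose that $|A_av|<d/2$ for some $a$ in the sum. Then $|D_av|^2\ge\frac34d^2$ by (\ref{eq:slack}), and $|\Delta|\ge d/2$. Otherwise, every patch $G_{A_a}$ separates the pair by an amount between $d/K'$ and $2d\le\eta^2s_a$. Hence $|p_a|\ge d/(2K')$ for all $a$. In both cases $|\Delta'|^2\ge d^2/(2K')^2-\epsilon d^2$. Each later layer decreases this by at most $\epsilon d^2$, so
\[
|\Phi(x)-\Phi(y)|^2\ge\Big(\frac1{4K'^2}-\frac1{n^2}\Big)d^2\ge\frac{d^2}{9K'^2}\,.\qedhere
\]
\end{proof}

\subsection{The recursive step}
\begin{lemma}\label{lem:rec}
If $(m,k,K)$ is achievable and $k,K\le n^{1/10}$, then so is
\[
\big(\,bm,\ \ 2\chi k+O(b\chi^3\beta^2),\ \ O(KR\beta^2)\,\big).
\]
\end{lemma}
\begin{proof}
Let $Z_0=\{x_1\}$. Cut the rest of the input into consecutive blocks $Y_1,\ldots,Y_b$ of $m$ points, where the last ones may be shorter or empty. Put $Z_j=Z_{j-1}\cup Y_j$ and $\rho_j=\dist(\cdot,Z_j)$.

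Consider a pair $x,y$ at distance $d>0$. Since $\rho_b(x)=0$, there is a least $j$ with $\eta^4\rho_j(x)\le d$. It follows that the pair falls into one of the three cases below. We construct maps for each case, independently of the pair.

\medskip\noindent\underline{\bf Case I:} $d\ge\eta^4\rho_0(x)$.

Use Lemma~\ref{lem:ext} with $Z=Z_0$ and the achievable triple $(1,1,1)$. It applies to the pair because $\rho_0(y)\le\rho_0(x)+d$. The dimension is $O(\chi\beta^2)$, and the contraction is $O(R\beta^{3/2})$.

\medskip\noindent\underline{\bf Case II:} $\eta^4\rho_j(x)\le d<\eta^{15}\rho_{j-1}(x)$ for some $j\ge1$.

We use one layered system, with a layer for each block. Layer $j$ has the gauge $\sigma_j=\eta^{10}\rho_{j-1}$, and its active centers are those in $Y_j$. Its patch $G_A$ is the map of Lemma~\ref{lem:ext} for the sequence $A(X\setminus Z_{j-1})$, whose initial segment is $A(Y_j)$.

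Conditions (L1) and (L3) hold with $\nu=b$. For (L2), let $a\in Y_j$ and $a'\in Y_{j'}$ be active, with $j'<j$ and with intersecting cells. Then
\[
\eta^{-10}s_a=\rho_{j-1}(a)\le|a-a'|\le3R(s_a+s_{a'}),
\]
so $s_a\le\eta^5s_{a'}$. The distance from $Aa$ to $A(Y_{j'})$ is at least $\sqrt\eta\,\rho_{j-1}(a)\ge\eta^{-9}s_a$. Lemma~\ref{lem:ext}(b) now gives the required smoothness, with $\omega=O(\chi\beta)$.

We check that layer $j$ handles the pair. First, $d<\eta^5\sigma_j(x)$. Next, $\rho_j(x)<\rho_{j-1}(x)$, so some $x'\in Y_j$ satisfies $|x-x'|=\rho_j(x)<\eta\,\sigma_j(x)$. Thus $x\in B_{x'}$, and every center with $\varphi_a(x)\ne0$ serves $x'$. Such a center is exposed no later than $x'$, so it lies in $Y_j$ and is active. Finally, suppose $|A(x-y)|\ge d/2$. Both $Ax$ and $Ay$ are within $2(\eta^{-4}+1)d\le\eta^{-5}|A(x-y)|$ of $A(Y_j)$. By Lemma~\ref{lem:ext}(a), the patch separates them by $d/(2K_1)$.

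Lemma~\ref{lem:glue} gives a map of dimension $2\chi k+O(b\chi^3\beta^2)$ that contracts these pairs by $O(KR\beta^{3/2})$.

\medskip\noindent\underline{\bf Case III:} $\eta^{15}\rho_j(x)\le d<\eta^4\rho_j(x)$ for some $j\ge0$.

Let $J=\lceil6\log(1/\eta)\rceil$. We use one layered system for each residue class modulo $J$. Its layers have the constant gauges $s=2^i$, with $i$ in the class, ordered by decreasing $s$. A center $a$ of the layer $s$ is active if
\[
100Rs\le\rho_j(a)\le\eta^{-15}s\qquad\mbox{for some }0\le j\le b .
\]
This can be decided when $a$ is exposed, since either $a\in Z_j$ or all of $Z_j$ precedes $a$. The patch $G_A$ is the map of Lemma~\ref{lem:sep} for the sequence $A(X)$ and the constant gauge $\eta^3s$.

Distinct scales in one system differ by a factor of at least $\eta^{-6}$. So each pair $(a,j)$ activates at most three layers, which gives (L1). The patches of the layer $s'$ are $\eta^4s'$-smooth at every point of their input, which gives (L2) with $\omega=\chi$. If an active cell of an earlier layer $s'$ meets $C_a$, its center is within $6Rs'$ of $a$. Hence $s'\le\rho_j(a)\le2\eta^{-15}s'$ for some $j$, and (L3) holds with $\nu=3(b+1)$.

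Given the pair, choose $s=2^i$ with $d/4<7R\eta^3s\le d/2$. Then $4\eta^{-2}d\le s\le\eta^{-3}d$, and so $\eta^{-1}s\le\rho_j(x)\le\eta^{-13}s$. Every center with $\varphi_a(x)\ne0$ is within $3Rs$ of $x$, and is therefore active. If $|A(x-y)|\ge d/2$, Lemma~\ref{lem:sep}(a) gives separation $\Omega(\eta^3s/\beta)=\Omega(d/(R\beta))$. Thus the layer $s$ handles the pair with contraction $O(R\beta)$. Lemma~\ref{lem:glue} gives $J$ maps, of total dimension $O(b\chi^3\beta^2)$.

\medskip
Concatenate all $J+2$ maps and divide by $2\sqrt{J+2}=O(\sqrt\beta)$. The result is non-expanding, and contracts every pair by $O(KR\beta^2)$.
\end{proof}

\subsection{The conclusion}\label{sec:concl}
Start from the achievable triple $(1,1,1)$ and apply Lemma~\ref{lem:rec} $h$ times. This covers $b^h\ge n$ points. We have $\chi\le2h^2n^{1/h^2}$ and $h^4\le\log n$. So the dimension and the contraction are at most
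\[
(2\chi)^h\cdot O(b\chi^3\beta^2)=n^{O(1/h)}\qquad\mbox{and}\qquad\big(O(R\beta^2)\big)^h=(2^{h^2}\log n)^{O(h)},
\]
respectively. The second quantity is $2^{O(\log^{3/4}n)}$. Hence, once $h$ exceeds a large constant, both stay below $n^{1/10}$ throughout the induction, as we assumed. This proves Theorem~\ref{th:JL}. \qed

\section{Online embedding into $\ell_p^k$}
We now combine the two upper bounds. Let $k_0$ and $K_0$ be the dimension and the contraction in Theorem~\ref{th:JL} for $h=\lfloor(\log n)^{1/4}\rfloor$. Both are $2^{O(\log^{3/4}n)}$.

\begin{theorem}\label{th:trade}
Let $2\le p\le\infty$ and $k_0\le k\le n$. Every $n$-point metric can be embedded online into $\ell_p^k$ with distortion
\[
\sqrt n\cdot k^{1/p-1/2}\cdot2^{O(\log^{3/4}n)} .
\]
By Theorem~\ref{th:NR}, this is optimal up to the last factor.
\end{theorem}
\begin{proof}
Theorem~\ref{th:two} with $\epsilon=1$ gives $O(n\log n)$ non-expanding coordinates, such that each pair is separated by a third of its distance in one of them. Divide the coordinates in advance into $t=\lfloor k/k_0\rfloor$ groups of size $O(n\log n/t)$. Each group is an online map into a Euclidean space, with expansion $O(\sqrt{n\log n/t})$. Feed its output to the algorithm of Theorem~\ref{th:JL}, and concatenate the $t$ results.

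On $\R^{k_0}$ we have $|u|/\sqrt{k_0}\le\|u\|_p\le|u|$. The final map therefore has expansion $O(t^{1/p-1/2}\sqrt{n\log n})$ and contraction at most $3K_0\sqrt{k_0}$. Since $t\ge k/(2k_0)$, its distortion is $O(K_0k_0\,k^{1/p-1/2}\sqrt{n\log n})$.
\end{proof}

With a single group and a constant $h$, the same proof embeds every metric online into $\ell_2$ of dimension $n^\alpha$ with distortion $\sqrt n\,(\log n)^{O(1/\alpha)}$, for any fixed $\alpha>0$. For $p=\infty$ we obtain the answer to the question of~\cite{NR} about intermediate dimensions, up to a subpolynomial factor.

\begin{corollary}
Let $3\le D\le\sqrt n$. The least dimension of a normed space into which all $n$-point metrics can be embedded online with distortion $D$ lies between $\lfloor n/2\rfloor/D^2$ and $2^{O(\log^{3/4}n)}\cdot n/D^2$. The upper bound is attained in $\ell_\infty$.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{th:NR}. Let $Q=2^{O(\log^{3/4}n)}$ be an upper bound on both $k_0$ and the last factor in Theorem~\ref{th:trade}. If $D\ge Q$, use that theorem with $p=\infty$ and $k=\lceil nQ^2/D^2\rceil$. If $D<Q$, use Theorem~\ref{th:two} with $\epsilon=1$.
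\end{proof}

\end{document}
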